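\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,hyperref}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\Hilb}{Hilb}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\zp}{\zeta^{\mathrm{perf}}_\Lambda}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\cO}{\mathcal{O}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
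\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Solomon zeta functions and the canonical threshold]{Solomon zeta functions of arithmetic surfaces and the canonical threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the abscissa of convergence of the Solomon zeta function of every normal ring $R\llbracket y,z\rrbracket/(f)$, where $R$ is the ring of integers in a nonarchimedean local field. It is the reciprocal of the canonical threshold of $f$. The proof rests on an explicit formula, in terms of an embedded resolution, for the partial zeta function that counts ideals of finite projective dimension. This formula extends Lustig's formula for regular rings. As an application, we compute the degree of ideal growth of every two-dimensional normal domain of the form $\Z[y,z]/(f)$, and find that it is always rational.
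\end{abstract}

\maketitle

\section{Introduction}

The Solomon zeta function of a commutative ring $\Lambda$ is the series
$$\zeta_\Lambda(s)=\sum_I|\Lambda/I|^{-s},$$
taken over the ideals of finite index \cite{Sol77}. For arithmetic orders, the effect of a singularity on this series is well understood. Bushnell and Reiner proved Solomon's conjecture that it only multiplies the zeta function of a maximal order by a Dirichlet polynomial \cite{BR80}, and Lynch has recently given an effective formula for that polynomial \cite{Lyn26}. In particular, singularities in dimension one do not change the rate of ideal growth.

By theorems of Berndt, Witt and Segal, the zeta function of a noetherian local ring with finite residue field converges somewhere if and only if the Krull dimension is at most two; see \cite{Seg97} and the introduction of \cite{Lyn23}. So dimension two is the remaining case in which there is an abscissa to determine. For a two-dimensional regular local ring $B$ with residue field $\F_q$, Lustig \cite{Lus55} proved that
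\begin{equation}\label{lustig}
\zeta_B(s)=\prod_{j\ge1}(1-q^{j-1-js})^{-1}.
\end{equation}
Lynch \cite{Lyn23} and Chan and Lynch \cite{CL24} extended this to orders on surfaces under smoothness hypotheses. For singular surfaces, work on the corresponding Hilbert schemes has concentrated on rational double points \cite{GNS18,Zhe17} and on constructing large families of ideals in the manner of Iarrobino \cite{Iar72,GL26}.

In this paper we find the abscissa for all normal hypersurface singularities, in equal and mixed characteristic. It turns out to be an invariant from birational geometry.

Let $R$ be the ring of integers in a nonarchimedean local field $K$, with uniformiser $t$ and residue field $\F_q$. Let $P=R\llbracket y,z\rrbracket$, and let $f\in P$ be a nonzero nonunit such that $\Lambda=P/(f)$ is normal. Choose a projective morphism $h:Y\to\Spec P$ with $Y$ regular, which is an isomorphism exactly away from the closed point, and such that the divisor of $f$ on $Y$ has simple normal crossings. Such an $h$ exists: blow up the closed point and apply \cite[Thm.~0.3]{CJS}. Let $E_0$ be the strict transform of $\Spec\Lambda$, and let $E_1,\dots,E_r$ be the components of the closed fibre. Write
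$$\operatorname{div}(f)=\sum_{i=0}^rN_iE_i,\qquad K_{Y/P}=\sum_{i=0}^rk_iE_i,$$
where $K_{Y/P}$ is cut out by the Jacobian ideal $\operatorname{Fitt}_0(\Omega_{Y/P})$. Thus $N_0=1$ and $k_0=0$. The \textit{canonical threshold} of $f$ is
$$\ct(f)=\min\{1,\ k_1/N_1,\ \dots,\ k_r/N_r\}.$$
It is the largest $c$ for which the pair $(\Spec P,\,c\operatorname{div}(f))$ has canonical singularities.

\begin{theorem}\label{main}
Let $\Lambda=R\llbracket y,z\rrbracket/(f)$ be normal. Then the abscissa of convergence of $\zeta_\Lambda(s)$ is $1/\ct(f)$.
\end{theorem}

One may compare this with Igusa's local zeta function, whose convergence is governed by the ratios $(k_i+1)/N_i$. Here the ratios are $k_i/N_i$, and they enter through their reciprocals. For example, if $2\le a\le b$ and the prime $p$ does not divide $ab$, then the abscissa for $\Z_p\llbracket y,z\rrbracket/(z^a+y^b+p^{ab})$ is $ab/(a+b)$; see Example \ref{brieskorn}. So the abscissa is not a function of the multiplicity.

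The \textit{degree of ideal growth} of a finitely generated ring is the abscissa of its zeta function. Equivalently, it is the upper limit of $\log(s_x)/\log x$, where $s_x$ is the number of ideals of index at most $x$.

\begin{corollary}\label{global}
Let $\mathcal A$ be a two-dimensional normal domain of the form $\Z[y,z]/(f)$ or $\F_q[x,y,z]/(f)$. Then the degree of ideal growth of $\mathcal A$ is the maximum of $2$ and the reciprocals of the canonical thresholds at its singular points. In particular, it is rational.
\end{corollary}

We deduce Theorem \ref{main} from an exact formula. Call an ideal \textit{perfect} if it has finite index and finite projective dimension, and let $\zp(s)$ be the part of $\zeta_\Lambda(s)$ contributed by the perfect ideals. In dimension one, the analogous series for a local order is Solomon's partial zeta function of the ideals isomorphic to the order. For a subset $\Sigma\subseteq\{0,\dots,r\}$ with $\Sigma\not\subseteq\{0\}$, let $E_\Sigma^\circ$ be the set of points that lie on $E_i$ exactly when $i\in\Sigma$. If it is nonempty, it is a variety over $\F_q$ of dimension $3-|\Sigma|$.

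\begin{theorem}\label{perfect}
Let $\Lambda=R\llbracket y,z\rrbracket/(f)$ be normal. Then we have
$$\log\zp(s)=\sum_{m\ge1}\frac1m\sum_{\Sigma\not\subseteq\{0\}}|E_\Sigma^\circ(\F_{q^m})|\,\frac{(q^m-1)^{|\Sigma|-1}}{q^m}\prod_{i\in\Sigma}\frac1{q^{m(1+k_i+(s-2)N_i)}-1}$$
as power series in $q^{-s}$. For real $s$, the series $\zp(s)$ converges if and only if $s>2-\ct(f)$.
\end{theorem}

The inner sum has the shape of Denef's formula for Igusa's zeta function \cite{Den87}. Expanding it expresses $\zp(s)$ as an infinite product of shifted zeta functions of the strata $E^\circ_\Sigma$. Our results concern ideals; we do not treat lattices of higher rank, non-normal rings or larger embedding dimension.

In Section \ref{sec_matrices}, we write the full zeta function as an average over perfect ideals:
\begin{equation}\label{average}
\zeta_\Lambda(s)=\gamma\sum_{J\text{ perfect}}|\Lambda/J|^{-2}\sum_{\chi\in\Lambda/J}|\Lambda\chi|^{1-s},\qquad\gamma=\prod_{i\ge2}(1-q^{-i}).
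\end{equation}
This is a Cohen--Lenstra moment computation of the kind introduced by Friedman and Washington \cite{FW89}; see \cite{LT16} for other local rings.

In Section \ref{sec_perfect}, we prove Theorem \ref{perfect}. The passage from the Hilbert scheme of the plane to \'etale algebras is due to Wood and Yasuda \cite{WY13,Yas14}, and the integration over ramified extensions adapts Serre's proof of his mass formula \cite{Ser78}.

In Section \ref{sec_annihilators}, we show that the inner sum in \eqref{average} is at most about $|\Lambda/J|^{1/s}$, provided that $\chi$ is restricted to a suitable submodule. This is where the reciprocal comes from: the average should then behave like $\zp(2-1/s)$. The proof compares Haar measure with a transfinite diameter, using leading monomials as in Zaharjuta's work \cite{Zah75}.

In Section \ref{sec_abscissa}, we remove the restriction, prove a matching lower bound, and give the applications.

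\section{Random Hilbert--Burch matrices}\label{sec_matrices}

Let $B$ be a two-dimensional complete Gorenstein local ring with residue field $\F_q$. For a perfect ideal $J$ of $B$, let $b(J)+1$ be its minimal number of generators. For a finite $B$-module $M$, let $M^\vee\simeq\Ext^2_B(M,B)$ be its Matlis dual. Put
$$\gamma_\sigma=\prod_{i=2}^{\sigma+1}(1-q^{-i}),\qquad c_{\sigma,b}=\prod_{i=0}^{b-1}(1-q^{i-\sigma}).$$
Thus $c_{\sigma,b}$ is the probability that $\sigma$ random vectors span $\F_q^b$. It increases to $1$ as $\sigma\to\infty$.

\begin{lemma}\label{matrices}
Let $\Phi:B^{\sigma+1}\to B^\sigma$ be a Haar-random matrix, and let $\mathcal I(\Phi)$ be its ideal of maximal minors.
\begin{enumerate}
\item If $J$ is perfect, then $\mathcal I(\Phi)=J$ if and only if $\coker\Phi\simeq(B/J)^\vee$. This event has probability $\gamma_\sigma c_{\sigma,b(J)}|B/J|^{-2}$.
\item If $B$ is a domain, then $\mathcal I(\Phi)$ is almost surely perfect.
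\end{enumerate}
\end{lemma}
\begin{proof}
(1) For $J=B$, this is the probability that $\Phi$ is surjective. Otherwise, put $b=b(J)$ and $M=(B/J)^\vee$. Dualising the Hilbert--Burch resolution of $B/J$ gives a minimal presentation $B^{b+1}\to B^b\to M\to0$ whose maximal minors generate $J$. The equivalence follows from this and the converse part of the Hilbert--Burch theorem.

Since $|\Aut M|=(1-q^{-1})|M|$, there are $c_{\sigma,b}|M|^{\sigma-1}/(1-q^{-1})$ submodules of $B^\sigma$ with quotient isomorphic to $M$. Each is minimally generated by $\sigma+1$ elements. So each is the image of $\Phi$ with probability $|M|^{-\sigma-1}\prod_{i=1}^{\sigma+1}(1-q^{-i})$. Multiplying gives the formula.

(2) By the Hilbert--Burch theorem, it suffices to show that $\mathcal I(\Phi)$ lies in no prime of height one. By induction on $\sigma$, the first $\sigma-1$ columns almost surely have rank $\sigma-1$ modulo every such prime. Almost surely, the first $\sigma$ columns have nonzero determinant. At each of the finitely many height-one primes containing this determinant, the last column fails to increase the rank only if it lies in a closed subgroup of infinite index.
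\end{proof}

\begin{proposition}\label{moment}
For each finite-index ideal $I$ of $\Lambda$, we have
$$|\Lambda/I|^{-1}=\gamma\sum_{J\text{ perfect}}|\Lambda/J|^{-2}\,\#\{\chi\in\Lambda/J:\Ann\chi=I\}.$$
Consequently, \eqref{average} holds for all real $s$, as an identity in $[0,\infty]$.
\end{proposition}
\begin{proof}
Take $B=\Lambda$. A given surjection $\Lambda^\sigma\to(\Lambda/I)^\vee$ kills the columns of $\Phi$ with probability $|\Lambda/I|^{-\sigma-1}$. Hence the expected number of surjections $\coker\Phi\to(\Lambda/I)^\vee$ tends to $|\Lambda/I|^{-1}$ as $\sigma\to\infty$. When $\mathcal I(\Phi)=J$, these surjections are dual to the embeddings $\Lambda/I\to\Lambda/J$. The first identity now follows from Lemma \ref{matrices} and monotone convergence. Multiplying by $|\Lambda/I|^{1-s}$ and summing over $I$ gives \eqref{average}.
\end{proof}

\section{The zeta function of perfect ideals}\label{sec_perfect}

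\subsection{An integral over the Hilbert scheme}

Let $\mathcal H_n$ be the set of ideals $\fz$ of $P$ such that $P/\fz$ is free of rank $n$ over $R$, and put $\mathcal H=\bigsqcup_{n\ge0}\mathcal H_n$. Then $\mathcal H_n$ is the set of $R$-points of $\Hilb^n(\mathbb A^2)$ whose special fibre is supported at the origin. The scheme $\Hilb^n(\mathbb A^2_\Z)$ is smooth over $\Z$, with irreducible fibres of dimension $2n$ \cite{Fog68}. So $\mathcal H_n$ has a canonical measure $d\fz$, in which each residue class modulo $t^M$ has mass $q^{-2nM}$.

\begin{proposition}\label{pushforward}
The ideal $\fz\Lambda$ is perfect for almost all $\fz\in\mathcal H$. For each perfect ideal $J$ of $\Lambda$, the set $\{\fz\in\mathcal H:\fz\Lambda=J\}$ has measure $|\Lambda/J|^{-2}$.
\end{proposition}
\begin{proof}
For $\fz\in\mathcal H$, let $b(\fz)+1$ be its minimal number of generators. Suppose that $g\in P$ is a nonzero nonunit and $\fz+gP$ has finite index. Then $g$ is regular on $P/\fz$, so the minimal resolution of $P/\fz$ stays exact modulo $g$. Therefore, the image of $\fz$ in $P/(g)$ is perfect, with the same value of $b$.

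Let $\Phi$ be a Haar-random $\sigma\times(\sigma+1)$ matrix over $P$. By Lemma \ref{matrices}(2) for $P/(t)$, almost surely $\mathcal I(\Phi)+tP$ has finite index. In that case $P/\mathcal I(\Phi)$ is zero or Cohen--Macaulay of dimension one, so $\mathcal I(\Phi)\in\mathcal H$. Lemma \ref{matrices}(1) for the rings $P/(t^M)$ shows that the law of $\mathcal I(\Phi)$ is $\gamma_\sigma c_{\sigma,b(\fz)}\,d\fz$. Comparing this with Lemma \ref{matrices} for $\Lambda$, with $\sigma$ large, proves both claims.
\end{proof}

For an \'etale $K$-algebra $L$, let $R_L$ be its maximal order, $\fm_L$ the radical of $R_L$, and $d(L)$ the valuation of its discriminant. Give $R_L$ Haar measure $1$. A pair $(y,z)\in\fm_L^2$ defines a homomorphism $\beta:P\to R_L$.

\begin{proposition}\label{etale}
For every nonnegative measurable function $F$ on $\mathcal H$, we have
$$\int_{\mathcal H}F(\fz)\,d\fz=\sum_L\frac{q^{-d(L)}}{|\Aut L|}\int_{\fm_L^2}F(\ker\beta)\,dy\,dz,$$
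where $L$ runs over the isomorphism classes of \'etale $K$-algebras.
\end{proposition}
\begin{proof}
The form $\Omega=\bigwedge_{i=1}^n dy_i\wedge dz_i$ descends to a nowhere vanishing form on the open subscheme of $\Hilb^n(\mathbb A^2_\Z)$ parameterising \'etale subschemes. Over $\mathbb Q$, it extends to a nowhere vanishing form on the whole Hilbert scheme \cite{Bea83}. Its divisor has no vertical component either, since the \'etale locus meets every fibre and the fibres are irreducible. Hence $d\fz=|\Omega|$, and the non-\'etale locus is a null set.

Almost every pair in $\fm_L^2$ generates $L$. On such pairs, the map $\beta\mapsto\ker\beta$ is an $|\Aut L|$-to-one covering of the set of $\fz$ with $(P/\fz)\otimes K\simeq L$. In the coordinates given by a basis of $R_L$, the pullback of $\Omega$ is the standard volume form times the discriminant of that basis, up to sign.
\end{proof}

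\subsection{Branches}

A \textit{branch} is a pair $(L,\beta)$ as above in which $L$ is a field. Let $\mu$ be the measure $q^{-d(L)}|\Aut L|^{-1}dy\,dz$ on the set of branches. For almost every $\beta$, we have $|P/(\ker\beta,f)|=|R_L/\beta(f)|$, because both sides are the inverse absolute value of the norm of $\beta(f)$. This quantity is multiplicative over the factors of an \'etale algebra. So Propositions \ref{pushforward} and \ref{etale} and the exponential formula give
\begin{equation}\label{exp}
\zp(s)=\exp\int|R_L/\beta(f)|^{2-s}\,d\mu
\end{equation}
for real $s$, as an identity in $[0,\infty]$.

Let $K_m/K$ be unramified of degree $m$. The branches of residue degree $m$ contribute $\frac1m\mu_m$ to $\mu$. Here $\mu_m$ is defined in the same way, using the totally ramified separable extensions of $K_m$ and their automorphisms over $K_m$. Every such branch lifts uniquely to a morphism $\Spec R_L\to Y$. It therefore has a centre $w\in Y(\F_{q^m})$, and an order of contact with each $E_i$ through $w$. These orders are almost always finite.

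\begin{lemma}\label{branches}
Let $Q=q^m$, let $w\in E^\circ_\Sigma(\F_Q)$, and let $(a_i)_{i\in\Sigma}$ be positive integers. The set of branches with centre $w$ and contact orders $a_i$ has $\mu_m$-measure
$$\frac1{Q(Q-1)}\prod_{i\in\Sigma}(Q-1)Q^{-(1+k_i)a_i}.$$
\end{lemma}
\begin{proof}
After an unramified base change, we may assume that $m=1$. Choose regular parameters $x_1,x_2,x_3$ at $w$ that include local equations for the $E_i$ with $i\in\Sigma$. Write $t=G(x)$, $y=G_2(x)$ and $z=G_3(x)$, with power series over $R$ that have no constant term. In characteristic $p$, take their coefficients in $\F_q$. Then $\widehat\cO_{Y,w}=R\llbracket x_1,x_2,x_3\rrbracket/(G-t)$, and the Jacobian determinant $j$ of $(G,G_2,G_3)$ is a local equation for $K_{Y/P}$.

Fix a totally ramified separable extension $L$, with valuation $\ord$. The branches $(L,\beta)$ with centre $w$ form the manifold $\{x\in\fm_L^3:G(x)=t\}$, on which $j\ne0$. On this manifold, $dy\wedge dz=\pm j\omega$, where $\omega=dx_1dx_2dx_3/dG$. For a triple $a$ of positive integers, let $V_L(a)$ be the $|\omega|$-volume of the compact subset where $\ord x_l=a_l$ for $l=1,2,3$. We claim that
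\begin{equation}\label{mass}
\sum_L\frac{q^{-d(L)}}{|\Aut L|}V_L(a)=\frac1{q(q-1)}\prod_{l=1}^3(q-1)q^{-a_l}.
\end{equation}
The lemma follows by multiplying by $|j|$ and summing over the orders of any parameters that do not define an $E_i$.

Let $\xi=(\xi_1,\xi_2,\xi_3)$, where $\xi_l=\sum_{n\ge1}[\xi_{l,n}]T^n\in R\llbracket T\rrbracket$ has independent uniformly distributed Teichm\"uller coefficients. Put $g_\xi=G(\xi)-t$. We have $G\not\equiv0\bmod t$, since $t\neq0$ on $Y$. So $g_\xi$ is almost surely a unit times an Eisenstein polynomial. Let $L_\xi$ be the extension that it defines.

This extension is almost surely separable. Indeed, in characteristic $p$ inseparability means that $\sum_l\partial_lG(\xi)\,d\xi_l/dT=0$. Since $j\ne0$, some $\partial_lG$ is nonzero. So this is a nontrivial analytic equation in the coordinates of $\xi$ over $\F_q((T^p))$, and it defines a null set.

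Let $\Pi$ be the set of uniformisers of $L$; it has volume $(q-1)q^{-2}$. For large $M$, we compute in two ways the measure of the set of pairs $(\xi,\pi)$, with $\pi\in\Pi$, such that $\ord_T\xi=a$ and $\ord g_\xi(\pi)\ge M$.

For fixed $\pi$, the point $\xi(\pi)$ is uniformly distributed in $\fm_L^3$, and its orders are $\ord_T\xi$. So the measure is $(q-1)q^{-2}\cdot q^3\cdot q^{-M}V_L(a)$.

Now fix $\xi$. If $\ord g_\xi(\pi)\ge M$, then the Eisenstein polynomial of $g_\xi$ has degree $[L:K]$ and is close to the minimal polynomial of $\pi$. Hence $\ord g_\xi'(\pi)=d(L)$. By Hensel's lemma, the admissible $\pi$ form disjoint balls of volume $q^{d(L)-M}$, one around each root of $g_\xi$ in $\Pi$. There are $|\Aut L|$ such roots if $L_\xi\simeq L$, and none otherwise.

Comparing the two computations, we obtain
$$\frac{q^{-d(L)}}{|\Aut L|}V_L(a)=\frac{\Pr(\ord_T\xi=a,\ L_\xi\simeq L)}{q(q-1)}.$$
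Summing over $L$ gives \eqref{mass}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{perfect}]
The branches in Lemma \ref{branches} have $|R_L/\beta(f)|=Q^{\sum N_ia_i}$. Substituting into \eqref{exp} and summing the geometric series gives the formula.

Put $c=2-s$ and $e_i=1+k_i-cN_i$. If $c<\ct(f)$, then $e_0>0$ and $e_i>1$ for $i\ge1$. The term indexed by $m$ and $\Sigma$ is then $O(q^{m(1-\sum_{i\in\Sigma}e_i)})$, so the series converges. If some $e_i\le0$, then a geometric series diverges; this includes the case $c\ge1$. If $0<e_i\le1$ for some $i\ge1$, then the Lang--Weil estimate bounds the terms with $\Sigma=\{i\}$ below by a positive multiple of $1/m$, for $m$ in an arithmetic progression. So the series diverges whenever $c\ge\ct(f)$.
\end{proof}

\begin{example}
Let $\Lambda$ be regular, so that every finite-index ideal is perfect. Let $h$ be the blow-up of the closed point. Then $(N_1,k_1)=(1,2)$, and $E_0$ meets $E_1=\mathbb P^2$ in a line. With $Q=q^m$, the inner sum in Theorem \ref{perfect} is
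$$\frac{Q}{Q^{s+1}-1}+\frac{Q^2-1}{Q(Q^{s+1}-1)(Q^{s-1}-1)}=\frac1{Q(Q^{s-1}-1)}.$$
This recovers Lustig's formula \eqref{lustig}.
\end{example}

\section{Annihilators in finite quotients}\label{sec_annihilators}

The ring $\Lambda$ is finite and generically \'etale over a subring $S=O\llbracket\theta\rrbracket$, where $O$ is a complete discrete valuation ring with residue field $\F_q$. This is Cohen's structure theorem, in the form due to Gabber when $\Lambda$ has characteristic $p$ \cite{KS18}. Since $\Lambda$ is Cohen--Macaulay, it is free over $S$, say of rank $e$. After translating $\theta$ by an element of the maximal ideal of $O$, we may assume that the discriminant does not vanish at $\theta=0$. Then $\bar\Lambda=\Lambda/\theta\Lambda$ is an $O$-order in an \'etale algebra. We fix these choices from now on.

Let $\varpi$ be a uniformiser of $O$, and let $v$ be the valuation on an algebraic closure of its fraction field, with $v(\varpi)=1$. For a polynomial $F$ over this algebraic closure and a nonempty compact open set $W\subseteq O^M$, put $v_W(F)=\min_{x\in W}v(F(x))$.

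\begin{lemma}\label{capacity}
For each $0<\varepsilon<1$, there is a constant $C=C(\varepsilon,q)$ with the following property. Let $W\subseteq O^M$ be compact and open, of volume $q^{-\nu}$. Let $F_1,\dots,F_N$ be a basis of the forms of degree $D$ in $M$ variables, and let $\delta$ be its determinant with respect to the monomial basis. Then
$$\frac1N\Bigl(\sum_{j=1}^Nv_W(F_j)-v(\delta)\Bigr)\le\frac DM\Bigl(\frac\nu{1-\varepsilon}+CM\Bigr).$$
\end{lemma}
\begin{proof}
Put $W_M=W$, and define $W_{i-1}\subseteq O^{i-1}$ from $W_i\subseteq O^i$ as follows. Sort the nonempty fibres of $W_i\to O^{i-1}$ by the integer $m\ge0$ for which their volume lies in $[q^{-m},q^{1-m})$. Some value $m_i$ accounts for a proportion at least $(1-q^{-\varepsilon})q^{-\varepsilon m_i}$ of $W_i$, since these proportions sum to $1$. Let $W_{i-1}$ be the set of base points of those fibres. Then
$$\vol(W_{i-1})\ge(1-q^{-\varepsilon})\,q^{(1-\varepsilon)m_i-1}\vol(W_i).$$
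As $\vol(W_0)=1$, we obtain $\sum_i(m_i+1)\le\nu/(1-\varepsilon)+CM$.

Suppose that $U\subseteq O$ has volume at least $q^{-m}$, and that $\xi$ is algebraic over $O$. The mean of $v(x-\xi)$ over $U$ is at most $m+q^m\sum_{j\ge m}q^{-j-1}\le m+1$. So a monic polynomial of degree $n$ has valuation at most $n(m+1)$ somewhere on $U$. Order the monomials lexicographically, with $x_M$ most significant. By induction on the number of variables, a polynomial $F$ with leading term $ax^\alpha$ satisfies
\begin{equation}\label{leading}
v_W(F)\le v(a)+\sum_i\alpha_i(m_i+1).
\end{equation}

Now apply Gaussian elimination to the $F_j$, beginning with the largest monomial. If this monomial has coefficient $a_j$ in $F_j$, pivot on a form that maximises $v_W(F_j)-v(a_j)$. This preserves $\delta$ and does not decrease any $v_W(F_j)$. We may therefore assume that the $F_j$ have distinct leading monomials. The lemma follows by averaging \eqref{leading}, since each $\alpha_i$ has mean $D/M$.
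\end{proof}

We apply the lemma to minors of the matrix of multiplication by $\chi$. They will be small on $W$ when $\Lambda\chi$ is small.

\begin{proposition}\label{annihilators}
Let $w,\varepsilon>0$. There is a constant $C$ such that, for every $k\ge1$ and every finite quotient ring $A=\Lambda/J$ with $\theta^k\in J$, we have
$$\sum_{\chi\in A}|\Lambda\chi|^{-w}\le q^{Ck}\,|A|^{\frac1{w+1}+\varepsilon}.$$
\end{proposition}
\begin{proof}
Write $|A|=q^\ell$ and $M=ek$, and let $D=\lceil M/w\rceil$. Using a basis of $\Lambda$ over $S$, identify $O^M$ with the set of elements $\chi=\sum_{i<k}\chi_i\theta^i$ in which each $\chi_i$ lies in the $O$-span of that basis. This set maps onto $A$. Fix $n$ for which the set $W$ of those $\chi$ that generate an ideal of order $q^n$ in $A$ is nonempty. Write $\vol(W)=q^{-\nu}$.

Let $O'$ be the ring of integers in a finite extension that splits $\bar\Lambda$, and let $\tau_1,\dots,\tau_e:\bar\Lambda\to O'$ be the $O$-algebra homomorphisms. Choose an integer $c$ with $\varpi^cO'^e\subseteq\bar\Lambda\otimes O'\subseteq O'^e$. Let $\eta_a\in\Lambda\otimes O'$ lift $\varpi^c$ times the $a$-th standard idempotent. We use the coordinates $u_{a,i}=\tau_a(\chi_i)$, and give $u_{a,i}$ weight $i$. Set $u_{a,i}=0$ unless $0\le i<k$.

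For $\rho\ge0$, let $J_\rho$ be the ideal of $\bar\Lambda$ consisting of the $b$ with $\theta^\rho b\in J+\theta^{\rho+1}\Lambda$. Let $g_{a,\rho}$ generate $\tau_a(J_\rho)O'$; it is a unit for $\rho\ge k$. Since $J_\rho\otimes O'\supseteq\varpi^c\prod_ag_{a,\rho}O'$ and $\sum_\rho\length(\bar\Lambda/J_\rho)=\ell$, we have
\begin{equation}\label{rows}
\sum_{a,\rho}v(g_{a,\rho})\ge\ell-cM.
\end{equation}
There is an $O$-linear map $\psi_{a,\rho}:\Lambda/\theta^{\rho+1}\Lambda\to O'[1/\varpi]$ that takes $J$ into $O'$ and satisfies $\psi_{a,\rho}(\theta^\rho b)=\tau_a(b)/g_{a,\rho}$. To construct it, first extend this formula modulo $O'$ to $\Lambda/(J+\theta^{\rho+1}\Lambda)$, using the injectivity of $O'[1/\varpi]/O'$. Then lift it on a free complement of $\theta^\rho\bar\Lambda$. We extend $\psi_{a,\rho}$ to be $O'$-linear.

Consider the tuples $\mathcal R=(\mathcal R_1,\dots,\mathcal R_e)$ in which $\mathcal R_a$ is a $D_a$-element subset of $\{0,\dots,k+D_a-2\}$ and $\sum_aD_a=D$. To each, attach the form of degree $D$
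$$F_{\mathcal R}(\chi)=\det\bigl(\psi_{a,\rho}(\chi\,\theta^i\eta_{a'})\bigr).$$
The rows are indexed by the pairs $(a,\rho)$ with $\rho\in\mathcal R_a$, and the columns by the pairs $(a',i)$ with $0\le i<D_{a'}$. For $\chi\in W$, the columns modulo $O'$ span a subquotient of $A\chi\otimes O'$. By Smith normal form, it follows that
\begin{equation}\label{small}
v_W(F_{\mathcal R})\ge-n.
\end{equation}

Each matrix entry is a linear form in variables of weight at most $\rho-i$. Its part of weight $\rho-i$ is $\varpi^cu_{a,\rho-i}/g_{a,\rho}$ if $a=a'$, and zero otherwise. Hence the part of $F_{\mathcal R}$ of highest weight is, up to sign,
$$\varpi^{cD}\prod_a\prod_{\rho\in\mathcal R_a}g_{a,\rho}^{-1}\cdot T_{\mathcal R},\qquad T_{\mathcal R}=\prod_a\det(u_{a,\rho-i})_{\rho\in\mathcal R_a,\ 0\le i<D_a}.$$
The $T_{\mathcal R}$ form a $\Z$-basis of the forms of degree $D$ in the $u_{a,i}$; this is the familiar triangularity of Jacobi--Trudi determinants. Indeed, their diagonal terms run through all monomials of degree $D$ exactly once. By the rearrangement inequality, every other term of $T_{\mathcal R}$ has a larger sum of squared weights. So the $F_{\mathcal R}$ also form a basis, which is triangular with respect to the $T_{\mathcal R}$.

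Let $N=\binom{M+D-1}{D}$ be the number of tuples. For fixed $a$ and $\rho<k$, the number of $D_a$-element sets containing $\rho$ equals the number of monomials of degree $D_a-1$ in $k$ variables. Therefore, $\rho\in\mathcal R_a$ for exactly $\binom{M+D-2}{D-1}=ND/(M+D-1)$ tuples. The change from the original coordinates to the $u_{a,i}$ has determinant of valuation at most $cM$. By \eqref{rows}, the determinant $\delta$ of the $F_{\mathcal R}$ in the original coordinates thus satisfies
$$\frac{v(\delta)}N\le2cD-\frac D{M+D-1}(\ell-cM).$$
Substitute this and \eqref{small} into Lemma \ref{capacity}, applied with a small $\varepsilon'$, and multiply by $M/D$. We obtain
$$\frac{M}{M+D-1}\,\ell\le\frac MD\,n+\frac\nu{1-\varepsilon'}+C'k.$$
By our choice of $D$, we have $M/D\le w$ and $M/(M+D-1)\ge w/(w+1)$. Also $\nu\le\ell$. Hence, for $\varepsilon'\le1/2$,
$$\ell-\nu-wn\le\frac\ell{w+1}+2\varepsilon'\ell+C'k.$$
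The elements of $A$ with $|\Lambda\chi|=q^n$ contribute $q^{\ell-\nu-wn}$ to our sum. There are at most $\ell+1$ values of $n$, so the result follows.
\end{proof}

\begin{corollary}\label{thick}
For each $s>1/\ct(f)$, there is a constant $C$ such that
$$\sum_{I\ni\theta^k}|\Lambda/I|^{-s}\le q^{Ck}\qquad\text{for all }k\ge1.$$
\end{corollary}
\begin{proof}
Choose $\varepsilon>0$ with $1/s+2\varepsilon<\ct(f)$, and put $k'=\lceil k/\varepsilon\rceil$. Let $A=\Lambda/J$ have order $q^\ell$, and let $A[\theta^k]$ be the submodule killed by $\theta^k$. The kernel of $A[\theta^k]\to A/\theta^{k'}A$ has the same length as $\theta^{k'}A/\theta^{k'+k}A$. This length is at most $k\ell/k'\le\varepsilon\ell$, because the lengths of $\theta^iA/\theta^{i+1}A$ are non-increasing. Passing to the quotient does not increase $|\Lambda\chi|$. So Proposition \ref{annihilators} for $A/\theta^{k'}A$, with $w=s-1$, gives
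$$\sum_{\chi\in A[\theta^k]}|\Lambda\chi|^{1-s}\le q^{C'k}|A|^{1/s+2\varepsilon}.$$
By Proposition \ref{moment}, the sum in the statement is at most $q^{C'k}\zp(2-1/s-2\varepsilon)$. This value of $\zp$ is finite by Theorem \ref{perfect}.
\end{proof}

\section{The abscissa of convergence}\label{sec_abscissa}

\subsection{The upper bound}

Corollary \ref{thick} handles the ideals of index $q^n$ that contain $\theta^k$ for some $k$ much smaller than $n$. We now split an arbitrary ideal into one of this kind and one that contains an element of bounded order. Let $\fn$ be the maximal ideal of $S$. The \textit{order} of an element of $S$ is its $\fn$-adic order.

\begin{lemma}\label{thin}
Let $H\ge1$ and $s>1$. Then $\sum|\Lambda/I|^{-s}$ converges, where $I$ runs over the finite-index ideals that contain an element of $S$ of order at most $H$.
\end{lemma}
\begin{proof}
We work on the resolution $E_0$ of $\Spec\Lambda$, and write $\cO$ for its structure sheaf. Its closed fibre is a curve over $\F_q$. So, by \eqref{lustig}, the sum $\sum_{\mathcal J}|\cO/\mathcal J|^{-s}$ over the ideal sheaves of finite colength converges for $s>1$.

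For each $I$, choose $g\in I\cap S$ of order at most $H$. On $E_0$, write $\operatorname{div}(g)=D_g+C_g$, where $D_g$ is exceptional and $C_g$ has no exceptional component. Divisorial valuations are locally constant on the compact set $S\setminus\fn^{H+1}$, so only finitely many $D_g$ occur. The curve $C_g$ is finite over $\Spec\Lambda$, say $C_g=\Spec B_g$. We have $\cO(-C_g)\simeq\cO(D_g)$, and $H^0(\cO(D_g))=\Lambda$ by normality. Hence $\Lambda/g\Lambda$ embeds in $B_g$, with cokernel contained in the finite module $H^1(\cO(D_g))$. So this cokernel has length at most some $c=c(H)$.

Put $\mathcal J=I\cO+\cO(-C_g)$. Then $|\cO/\mathcal J|=|B_g/IB_g|\le q^c|\Lambda/I|$. It remains to show that $I\mapsto\mathcal J$ has fibres of bounded size.

Every ideal of $S/gS$ is generated by $H$ elements, so every ideal of $\Lambda/g\Lambda$ is generated by $eH$ elements. Therefore, $I/g\Lambda$ has colength at most $eHc$ in $IB_g$. It follows that $I$ has colength at most $eHc$ in $I'=H^0(\mathcal J)\subseteq\Lambda$. Moreover, $I'$ is generated by $eH+1$ elements. A module with a bounded number of generators has a bounded number of submodules of bounded colength.
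\end{proof}

\begin{lemma}\label{splitting}
Let $I$ be an ideal of $\Lambda$ of index $q^n$, and put $\mathfrak i=I\cap S$. Suppose that $k(k+1)/2>n$, and let $d=\length\bigl((\fn^k+\mathfrak i)/(\fn^{k+1}+\mathfrak i)\bigr)$. Then there is $g\in S$ of order at most $d$ with $g\fn^k\subseteq I$. Moreover, put $I_0=I+g\Lambda$ and $I_1=(I:g)$. Then $I_0/I\simeq\Lambda/I_1$, and $I_0$ has at most $2q^{(e+2)e^2dk}$ submodules with quotient isomorphic to $\Lambda/I_1$.
\end{lemma}
\begin{proof}
The $S$-module $U=\fn^k(S/\mathfrak i)$ has $d$ generators. For the first claim, it suffices to show that $\operatorname{Fitt}_0(U)\not\subseteq\fn^{d+1}$. We may check this after a flat extension that makes the residue field infinite. As $\mathfrak i\not\subseteq\fn^k$, we can choose regular parameters $x,x'$ such that $\mathfrak i$ contains an element of order less than $k$ whose initial form is not divisible by $x$. By Nakayama's lemma, $\fn U=xU$. So $x'$ acts on the generators of $U$ as $x\Psi$ for some $d\times d$ matrix $\Psi$. Then $\det(x'-x\Psi)$ lies in $\operatorname{Fitt}_0(U)$ and has order $d$.

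The isomorphism $I_0/I\simeq\Lambda/I_1$ is clear. Put $A_i=\Lambda/I_i$. We may assume that $A_0$ and $A_1$ are nonzero. Both are generated by $e$ elements over $S$, and $gA_0=\fn^kA_1=0$. We have
$$\length A_1[g]=\length(A_1/gA_1)\le e\length\bigl(S/(g,\fn^k)\bigr)\le edk.$$
Similarly, taking $x$ to be a general parameter after the same flat extension,
$$\length A_0[\fn^k]\le\length A_0[x^k]=\length(A_0/x^kA_0)\le edk.$$
So $\Hom_S(A_0,A_1)$ and $\Hom_S(A_1,A_0)$ have length at most $e^2dk$. Over the regular ring $S$, the second module is dual to $\Ext^2_S(A_0,A_1)$, and the Euler characteristic of a pair of finite modules vanishes. Hence $\length\Ext^1_S(A_0,A_1)\le2e^2dk$.

An extension of $\Lambda$-modules that splits over $S$ is determined by $e$ elements of $\Hom_S(A_0,A_1)$, which record the action of a basis of $\Lambda$. Thus $\length\Ext^1_\Lambda(A_0,A_1)\le(e+2)e^2dk$. Finally, the number of submodules in question is at most
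$$\frac{|\Hom_\Lambda(I_0,A_1)|}{|A_1^\times|}\le\frac{|A_1|\,|\Ext^1_\Lambda(A_0,A_1)|}{|A_1^\times|}\le2\,|\Ext^1_\Lambda(A_0,A_1)|.\qedhere$$
\end{proof}

\begin{proposition}\label{upper}
The series $\zeta_\Lambda(s)$ converges for $s>1/\ct(f)$.
\end{proposition}
\begin{proof}
Let $a_n$ be the number of ideals of index $q^n$. Fix $s>1/\ct(f)$ and $\delta>0$, and choose $H$ with $\delta\log H>2$. Let $I$ have index $q^n$, with $n$ large. The numbers $d=d(k)$ of Lemma \ref{splitting} satisfy $\sum_kd(k)\le n$. Hence there is an integer $k\in[\delta n/H,\delta n]$ with $kd(k)\le\delta n$, since otherwise the sum would exceed $\delta n(\log H-o(1))$. In particular, $d(k)\le H$.

Lemma \ref{splitting} now gives a pair $(I_0,I_1)$ with $|\Lambda/I_0||\Lambda/I_1|=q^n$. Here $I_0$ contains an element of $S$ of order at most $H$, and $I_1$ contains $\theta^{\lfloor\delta n\rfloor}$. Each pair comes from at most $2q^{(e+2)e^2\delta n}$ ideals $I$. By Lemma \ref{thin} and Corollary \ref{thick},
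$$a_nq^{-sn}\le C_H\,q^{((e+2)e^2+C)\delta n},$$
where $C_H$ is independent of $n$, and $C$ is independent of both $n$ and $\delta$. Letting $n\to\infty$ and then $\delta\to0$, we obtain $\limsup a_n^{1/n}\le q^s$. This holds for every $s>1/\ct(f)$.
\end{proof}

\subsection{The lower bound}

\begin{proposition}\label{lower}
If $i\ge1$ and $1<s<N_i/k_i$, then $\zeta_\Lambda(s)$ diverges.
\end{proposition}
\begin{proof}
Write $E=E_i$ and $N=N_i$. Let $\fa_j$ be the ideal of elements of $P$ that vanish to order at least $j$ along $E$. Put $G_j=\fa_j/\fa_{j+1}$ and $g_j=\dim_{\F_q}G_j$. Since $(\fa_\lambda:f)=\fa_{\lambda-N}$, we have
\begin{equation}\label{colength}
\length(\Lambda/\fa_\lambda\Lambda)=\sum_{\lambda-N\le j<\lambda}g_j.
\end{equation}

The space $G_j$ embeds in $H^0(E,\cO_E(-jE))$, so $g_j=O(j^2)$. Every function on the surface $E$ is a ratio of two elements of some $G_j$, so some $G_j$ contains three algebraically independent elements. Therefore, $V=\limsup g_j/j^2$ is finite and positive. Moreover, $\bigoplus G_j$ is a domain with $G_j\ne0$ for all large $j$. So there is a constant $j_0$ such that $g_{j'}\ge g_j$ whenever $j'\ge j+j_0$. Hence we may let $\lambda\to\infty$ through a sequence on which \eqref{colength} is $(NV+o(1))\lambda^2$.

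Choose $m=(V+o(1))\lambda^2$, divisible by the degree of the constant field of $E$, such that $m\ge\lambda+g_j$ for all $j<\lambda$. Call a point of $E^\circ_{\{i\}}(\F_{q^m})$ \textit{good} if no nonzero element of any $G_j$ with $j<\lambda$ vanishes there. Each such element vanishes on a curve of degree $O(\lambda)$. So the number of points that are not good is $O(\lambda^2q^{m-\lambda}q^m)$. By the Lang--Weil estimate, there are at least $q^{2m}/2$ good points once $\lambda$ is large.

Consider the branches of residue degree $m$ that have a good centre and contact order $1$ with $E$. By Lemma \ref{branches}, they have $\mu$-measure at least $q^{-mk_i}/(2m)$. If an element of $P$ vanishes on such a branch, then its initial form in $\bigoplus G_j$ vanishes at the centre. Hence $\ker\beta\subseteq\fa_\lambda$. Put $\ell=mN$. By Propositions \ref{pushforward} and \ref{etale},
\begin{equation}\label{many}
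\sum_J|\Lambda/J|^{-2}\ge\frac{q^{-mk_i}}{2m},
\end{equation}
where $J$ runs over the perfect ideals of index $q^\ell$ contained in $\fa_\lambda\Lambda$.

For these ideals, $\fa_\lambda\Lambda/J$ has length $o(\ell)$. Put $\lambda'=\lceil\lambda/s\rceil$, and let $\chi\in\fa_{\lambda-\lambda'}\Lambda/J$. By \eqref{colength} and the definition of $V$, there are at least $q^{\ell(1-(1-1/s)^2-o(1))}$ such elements. Each satisfies $\fa_{\lambda'}\chi\subseteq\fa_\lambda\Lambda/J$, so that $|\Lambda\chi|\le q^{\ell(1/s^2+o(1))}$. Therefore,
$$\sum_{\chi\in\Lambda/J}|\Lambda\chi|^{1-s}\ge q^{\ell(1/s-o(1))}$$
uniformly in $J$. By \eqref{average} and \eqref{many}, we have $\zeta_\Lambda(s)\ge q^{m(N/s-k_i-o(1))}$, which tends to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Theorem \ref{perfect}, we have $\zeta_\Lambda(1)\ge\zp(1)=\infty$. Together with Proposition \ref{lower}, this shows that the abscissa is at least $1/\ct(f)$. Proposition \ref{upper} gives the reverse inequality.
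\end{proof}

\subsection{Applications}

\begin{proof}[Proof of Corollary \ref{global}]
The series $\zeta_{\mathcal A}(s)$ is the product of the zeta functions of the completed local rings of $\mathcal A$. Let $U$ be the regular locus, and let $\zeta_U$ be its Hasse--Weil zeta function, which has abscissa $2$. By \eqref{lustig}, the points of $U$ contribute $\prod_{j\ge1}\zeta_U(j(s-1)+1)$. This product also has abscissa $2$.

There are only finitely many other points. At each of them, the completed local ring has the form $R\llbracket y,z\rrbracket/(f)$, where $R$ is a ring of Witt vectors or of power series over the residue field. All the factors have nonnegative coefficients and constant term $1$, so the result follows from Theorem \ref{main}.
\end{proof}

\begin{example}\label{brieskorn}
Let $f=z^a+y^b+t^c$, where $2\le a\le b$, the product $ab$ is prime to $q$, and $c\ge l=\operatorname{lcm}(a,b)$. Then $\Lambda$ has an isolated singularity, and $f$ is nondegenerate for its Newton polyhedron in the parameters $t,y,z$. So we may take $h$ to be a toric resolution. Its exceptional divisors correspond to triples of positive integers $(w_t,w_y,w_z)$, with
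$$k=w_t+w_y+w_z-1,\qquad N=\min(cw_t,\,bw_y,\,aw_z).$$
Thus $k/N\ge1/a+1/b$, with equality for the triple $(1,l/b,l/a)$, which we may include in the fan. Hence $\ct(f)=1/a+1/b$, as over the complex numbers \cite{Ste09}, and $\zeta_\Lambda(s)$ has abscissa $ab/(a+b)$. For instance, the abscissa for $\Z_7\llbracket y,z\rrbracket/(z^5+y^6+7^{30})$ is $30/11$.
\end{example}

\end{document}
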